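# Chromatic Tannakian Categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Deligne's criterion for Tannakian categories in the $T(n)$-local setting, at all primes and all heights $n\ge1$. A dualizable object is locally free of rank $r$ if and only if it has dimension $r$ and is killed by the Schur functors that kill $\mathbb Z_p^r$. The same statement is false in characteristic $p$. It follows that a category generated by such objects has enough fiber functors to modules over Lubin–Tate theories, which extends the chromatic Nullstellensatz from rings to categories. As applications, we describe all symmetric fusion categories over a Lubin–Tate theory, and show that the $\mathbb T$-action on the dimension of any Schur-bounded object is trivial.

## 1 Introduction

Given a symmetric monoidal category, one would like to know whether its objects are vector spaces with extra structure, that is, whether it admits a fiber functor. In characteristic $0$ the answer is Deligne's criterion [Del90, §7]. An object $X$ of dimension $r$ with $\Lambda^{r+1}X=0$ becomes free over a faithfully flat algebra, so a category made of such objects is Tannakian.

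In characteristic $p$ the criterion fails. For $p\ge5$, the Verlinde category contains an object of dimension $2$ with $\Lambda^3X=0$ and $\mathrm{Sym}^{p-1}X=0$, and this object is not locally free. There is an infinite tower of such categories [BEO23], and the known criteria include conditions on Frobenius functors [Cou20, CEO23].

The chromatic heights lie between these two cases. By the Nullstellensatz of Burklund, Schlank and Yuan [BSY22], the algebraically closed fields of height $n$ are the Lubin–Tate theories $E(L)$. Keidar and Ragimov [KR25] compare the category $\mathrm{Mod}^\wedge_{E(L)}$ with super vector spaces. They test the comparison on twisted graded categories, and find that the braiding characters attached to the dual stable stems are those of $E(L)$ or $\Sigma E(L)$. That work, like the orientability conjecture [BCSY24, Conjecture 7.10] which motivates it, concerns invertible objects.

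The question behind it is whether Deligne's theorem itself holds at height $n$. In higher rank there are no Picard spectra or Thom spectra to work with, and since the residue field has characteristic $p$, one might expect Verlinde categories to appear. We show that the criterion holds exactly as in characteristic $0$.

Fix a prime $p$, a height $n\ge 1$ and a finite complex $F$ of type $n$. By a *tensor category* we mean a presentably symmetric monoidal $\infty$-category $\mathcal C$ under $\mathrm{Sp}_{T(n)}$ in which $F\otimes\mathbb 1$ is compact. Modules over a $T(n)$-local commutative ring, and twisted graded categories over them, are examples. So is the $T(n)$-localized Ind-completion of any small rigid stable category.

A *geometric point* of $\mathcal C$ is a map of commutative rings $\mathrm{End}(\mathbb 1)\to E(L)$. A commutative algebra $R$ is a *cover* if $R\otimes B\ne0$ for every nonzero associative algebra $B$.

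**Definition.** A dualizable object $X$ has *rank $r$* if

1. $\dim X=r$ at every geometric point, and
2. every idempotent of $\mathbb Z_p[\Sigma_N]$ which is zero on $(\mathbb Z_p^r)^{\otimes N}$ is zero on $X^{\otimes N}$, for all $N$.

Condition (2) holds as soon as the antisymmetrizer $\sum\mathrm{sgn}(g)g$ is null on $X^{\otimes(r+1)}$, since that element generates the annihilator of $(\mathbb Z_p^r)^{\otimes N}$ [dCP76, §4].

**Theorem A** (Theorem 4.9). *A dualizable object $X$ in a tensor category has rank $r$ if and only if there is a cover $R$ with $R\otimes X\simeq R^{\oplus r}$ as $R$-modules.*

A *fiber functor* is a colimit preserving symmetric monoidal functor $\omega\colon\mathcal C\to\mathrm{Mod}^\wedge_{E(L)}$.

**Theorem B** (Theorem 4.10). *Let $\mathcal C$ be a tensor category generated under colimits and desuspensions by objects of finite rank. For every nonzero associative algebra $B$ there is a fiber functor $\omega$ with $\omega(B)\neq0$. In particular, $\mathcal C$ has a fiber functor if it is nonzero, and fiber functors detect the vanishing of dualizable objects.*

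When $\mathcal C$ is generated by its unit, this is the existence of enough geometric points proved in [BSY22], which we use as an input.

### 1.1 Fusion categories

Over $\mathbb C$, every symmetric fusion category is the category of representations of a finite group, up to a parity twist [Del02]. At height $n$ the twist is absorbed by the suspension, and the $p$-part of the group moves up by $n$ degrees.

**Theorem C** (Theorem 5.3). *After enlarging $L$, every symmetric fusion category over $E(L)$ is isomorphic to $\mathrm{Fun}(\mathcal X,\mathrm{Mod}^\wedge_{E(L)})$ for a connected space $\mathcal X$. The group $\pi_1\mathcal X$ is finite of order prime to $p$, the group $\pi_{n+1}\mathcal X$ is a finite $p$-group, and all other homotopy groups vanish.*

### 1.2 The circle action on the dimension

The dimension of a dualizable object carries an action of the circle $\mathbb T$, and this action determines the braiding character [KR25, Theorem B]. In general it can be arbitrary [Ram26]. Keidar and Ragimov prove that its restrictions to finite subgroups are trivial in their examples. We call $X$ *Schur-bounded* if it satisfies condition (2) above with $\mathbb Z_p^r$ replaced by some super lattice $\mathbb Z_p^{a|b}$.

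**Theorem D** (Theorem 3.1). *If $\mathrm{End}(\mathbb 1)=E(L)$ and $X$ is dualizable and Schur-bounded, then $\dim X\in E(L)^0(B\mathbb T)$ is a constant integer.*

### 1.3 The method and related work

Following Deligne, we split a copy of the unit off $X$ by inverting the coevaluation $\delta$ in the free commutative algebra on $X\oplus X^\vee$. The problem is to show that $\delta$ is not nilpotent. This requires control of the homotopy coherent action of $\Sigma_m$ on $X^{\otimes m}$, about which the hypotheses say nothing directly.

We get this control by counting. An object of nonzero integer dimension is faithful, even when $p$ divides the dimension. This bounds the size of an object from below in terms of its dimension, and it is what excludes the Verlinde categories. A cell structure bounds the size from above. For $X^{\otimes p}_{hC_p}$ we show that the two bounds agree, using Theorem D and the Steinberg modules as in Haboush's proof of geometric reductivity [Hab75]. Hence symmetric powers preserve finite rank, and no cells can cancel in them. It follows that extensions between objects of finite rank split locally, and this is enough to rigidify the braiding.

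At height $0$, results of this kind are due to Deligne [Del90, Del02] and O'Sullivan [OS05], and for stable categories to Iwanari [Iwa18] and Hyslop [Hys26], the latter building on [BHR26]. Hyslop treats all Schur-finite objects, including those of mixed parity. We do not obtain that generality. Theorem B covers even objects, odd objects and everything they generate, but we do not know whether every Schur-bounded object is locally perfect at positive height. Some finiteness hypothesis is necessary, by [Ram26].

### 1.4 Organization

In Section 2 we set up upper and lower bounds for objects in terms of Schur functors. In Section 3 we prove Theorem D and show that symmetric powers preserve finite rank. In Section 4 we split extensions, describe the braiding, and deduce Theorems A and B. Section 5 treats fusion categories.

### 1.5 Conventions

1. "Category" means $\infty$-category, and "algebra" means associative algebra. We write $h\mathcal C$ for the homotopy category and $[X,Y]$ for its morphisms.
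2. $\Gamma=\hom(\mathbb 1,-)\colon\mathcal C\to\mathrm{Sp}_{T(n)}$. It preserves colimits, because $F\otimes\mathbb 1$ is compact.
3. $E=E(L)$ is a Lubin–Tate theory of height $n$ over an algebraically closed field $L$. Its ring $E_0$ has maximal ideal $\mathfrak m=(u_0=p,u_1,\dots,u_{n-1})$. We put $K=\bigotimes_i E/u_i$. The ideal $\mathfrak m$ acts by zero on $K$.
4. $\mathrm{Sym}^mX=(X^{\otimes m})_{h\Sigma_m}$. Homotopy orbits and homotopy fixed points of finite groups agree in a tensor category [CSY22]. Hence they preserve dualizable objects and commute with base change.
5. $[a|b]$ is the super lattice $\mathbb Z_p^{a|b}$, and $[a]=[a|0]$.

## 2 Schur functors and rank

In Section 2.1 we collect the consequences of the Nullstellensatz that we need. In Section 2.2 we compare objects with super lattices, and in Section 2.3 we apply this to objects of finite rank.

### 2.1 Geometric points and faithful objects

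**Definition 2.1.** A tensor category is *normalized* if $\Gamma(\mathbb 1)\simeq E(L)$ for some $L$.

If $R$ is a commutative algebra in a tensor category $\mathcal C$, then $\mathrm{Mod}_R(\mathcal C)$ is a tensor category. For $R=\mathbb 1\otimes_{\Gamma(\mathbb 1)}E(L)$ it is normalized, and we call it the base change to the geometric point.

**Lemma 2.2.** *Let an algebra $R$ be a filtered colimit of pointed objects $\mathbb 1\to R_i$. Suppose $B\otimes R=0$ for a nonzero algebra $B$. Then there is a nonzero algebra $B'$ such that $B'\otimes(\mathbb 1\to R_i)$ is null for all large $i$. In particular, a filtered colimit of covers is a cover.*

*Proof.* By compactness, $F\otimes\mathbb 1\to F\otimes B\otimes R_i$ is null for large $i$. Take $B'=\mathrm{End}(F)\otimes B$. ∎

**Lemma 2.3** ([BSY22]). *Every nonzero algebra $B$ stays nonzero after base change to some geometric point.*

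*Proof.* An algebra $B$ vanishes if and only if $\Gamma B$ does. So we may assume that $\mathcal C$ is the category of $T(n)$-local modules over $A=\Gamma(\mathbb 1)$.

By [BSY22, Theorem 5.1] there is a map $A\to E(P)$, with $P$ perfect of Krull dimension $0$, such that a map of compact modules which becomes null over $E(P)$ is $\otimes$-nilpotent. If $B\otimes E(P)=0$, then $F\otimes A\to F\otimes B$ factors through such a map. This gives $F^{\otimes k}\otimes B=0$ for some $k$, a contradiction.

Each residue field of $P$ is a filtered colimit of direct factors of $P$. By Lemma 2.2 and the quasi-compactness of $\mathrm{Spec}\,P$, the algebra $B$ survives at some residue field, and hence at its algebraic closure. ∎

An object $Y$ is *faithful* if $Y\otimes W=0$ implies $W=0$. For example, $K$ is faithful in a normalized category.

**Lemma 2.4.** *In a tensor category, a dualizable object $Y$ whose dimension is a nonzero integer is faithful.*

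*Proof.* Let $C$ be the cofiber of $Y^\vee\otimes Y\to\mathbb 1$, and let $\Lambda=\mathrm{colim}_k\,C^{\otimes k}$. This is an idempotent commutative algebra with $\Lambda\otimes Y=0$, and $\Lambda\otimes W\simeq W$ whenever $Y\otimes W=0$. The integer $\dim Y$ vanishes in $\pi_0\Gamma\Lambda$. Therefore $\Gamma\Lambda$ has no map to any $E(L)$, and $\Lambda=0$ by Lemma 2.3. ∎

### 2.2 Upper and lower bounds

Let $\mathcal H$ be an idempotent complete, $\mathbb Z_p$-linear, additive symmetric monoidal $1$-category. Assume that its dualizable objects of nonzero integer dimension are faithful. This holds for $h\mathcal C$ by Lemma 2.4, and it holds whenever $\mathcal H$ is rational.

For an idempotent $e\in\mathbb Z_p[\Sigma_N]$ write $e(Y)=eY^{\otimes N}$. More generally, for a finitely generated projective right $\mathbb Z_p[\Sigma_N]$-module $P$ write $P(Y)=P\otimes_{\mathbb Z_p[\Sigma_N]}Y^{\otimes N}$.

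**Definition 2.5.** Let $U$ be a super lattice. We write

- $Y\le U$ if $e(U)=0$ implies $e(Y)=0$, for all $e$;
- $Y\ge U$ if $e(U)\ne0$ implies that $e(Y)$ is faithful, for all $e$.

The same implications then hold for all $P$. Both relations hold between $\Sigma\mathbb 1$ and $[0|1]$.

We will use Smith's idempotents [Rav92, Appendix C]. The partition $\lambda=(p-1)\cdot(k,k-1,\dots,1)$ has no hook length divisible by $p$. So its normalized Young symmetrizer $e_k$ is a $p$-local idempotent. It kills $[a|b]$ if and only if $\lambda_{a+1}>b$ [BR87]. In particular, every super lattice is killed by some $e_k$, and $e_{c+1}$ kills $[c]$ but not $[c+1]$.

**Lemma 2.6.**

1. *Both relations are compatible with direct sums and with tensor products.*
2. *The relation $Y\le U$ passes to retracts and duals, and is preserved by $\mathbb Z_p$-linear symmetric monoidal functors.*
3. *Let $Y'\to Y\to Y''$ be a cofiber sequence in $\mathcal C$ with $Y'\le U'$ and $Y''\le U''$. Then $Y\le U'\oplus U''$.*
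4. *If $Y$ is dualizable and $\dim Y=\ell\in\mathbb N$, then $Y\ge[\ell]$.*
5. *If $Y\le U$ is dualizable and $\mathrm{End}_{\mathcal H}(\mathbb 1)$ is a domain of characteristic $0$, then $\dim Y\in\mathbb Z$.*

*Proof.* (1) The field $\mathbb F_p$ is a splitting field for the symmetric groups. So a finitely generated projective module over $\mathbb Z_p[\Sigma_i\times\Sigma_j]$ is a sum of external products of projectives. Apply this to the restrictions of $P$ to Young subgroups, and to its induction along the diagonal. We find that $P(Y\oplus Y')$ and $P(Y\otimes Y')$ are sums of terms $P_i(Y)\otimes P_i'(Y')$, by formulas which do not depend on $\mathcal H$. For super lattices, such a term vanishes exactly when one of its factors does. A tensor product of faithful objects is faithful. The claim follows.

(2) Only the case of duals needs comment. We have $e(Y^\vee)=e^*(Y)^\vee$, where $*$ is the anti-involution of the group ring, and $U\cong U^\vee$.

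(3) The object $Y^{\otimes N}$ has a finite equivariant filtration with associated graded $(Y'\oplus Y'')^{\otimes N}$. An idempotent which is zero on the graded pieces is nilpotent, hence zero.

(4) The trace of a permutation with $c$ cycles is $\ell^c$. So $\dim e(Y)$ is the rank of $e([\ell])$.

(5) Some $e_k$ kills $Y$, and $\dim e_k(Y)$ is a nonzero multiple of $\prod_{(i,j)\in\lambda}(\dim Y+j-i)$. ∎

The next lemma says that there is no room left between the two bounds.

**Lemma 2.7.** *If $Y\ge U$ and $Y\oplus W\le U$, then $W=0$.*

*Proof.* Let $N\geq 1$ be minimal such that $P(U)=0$ for some nonzero projective $\mathbb Z_p[\Sigma_N]$-module $P$. Let $P'$ be its restriction to $\Sigma_{N-1}$. By minimality $P'(U)\ne0$, so $P'(Y)$ is faithful. But $P'(Y)\otimes W$ is a summand of $P(Y\oplus W)=0$. ∎

**Lemma 2.8.** *Let $Y$ be dualizable with $\dim Y=\ell\in\mathbb N$. Suppose that $Q\ge U$ with $U\neq0$, that $Q'\ge U'$, and that*
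$$(Y\oplus Q')\otimes Q\le([\ell]\oplus U')\otimes U.$$
*Then $Y\le[\ell]$.*

*Proof.* Let $e\in\mathbb Z_p[\Sigma_N]$ kill $[\ell]$, and write $Y^{\otimes N}=e(Y)\oplus Y_0$. Then $\dim Y_0=\ell^N$, so $Y_0\ge[\ell]^{\otimes N}$. Expanding the tensor power, we get
$$\big((Y\oplus Q')\otimes Q\big)^{\otimes N}\cong\big(e(Y)\otimes Q^{\otimes N}\big)\oplus Y_1,\qquad Y_1\ge\big(([\ell]\oplus U')\otimes U\big)^{\otimes N}.$$
By Lemma 2.7, $e(Y)\otimes Q^{\otimes N}=0$. The object $Q$ is faithful, because $U\ne0$. ∎

**Lemma 2.9.** *Let $\kappa=[2^{n-1}|2^{n-1}]$. In a normalized category, $K\le\kappa$ and $K\ge\kappa$.*

*Proof.* The first relation follows from the cell structure of $K$.

For the second, write $K_*M=\pi_*(K\otimes_E M)$. The cell filtration gives $\dim_{K_*}K_*e(K)\le\mathrm{rank}\,e(\kappa)$, and likewise for $1-e$. The two left sides add up to $2^{nN}$, and so do the two right sides. Hence equality holds. If $e(\kappa)\ne0$, then $K\otimes e(K)$ is a nonzero sum of shifts of $K$, so $e(K)$ is faithful. ∎

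### 2.3 Objects of finite rank

Let $\mathcal C$ be normalized. A dualizable object $Y$ then has rank $r$ exactly when $\dim Y=r$ and $Y\le[r]$. This property is preserved by base change.

**Lemma 2.10.** *Objects of finite rank are closed under tensor products, duals, extensions and retracts.*

*Proof.* The first three follow from Lemma 2.6, since the dimension is additive in cofiber sequences.

Let $Y_1\oplus Y_2$ have rank $r$. Then $d_i=\dim Y_i$ is an integer, by Lemma 2.6(5). If $d_1>r$, then $e_{r+1}(Y_1)$ is both zero and faithful, which is impossible. The same holds for $d_2$, so both $d_i$ are nonnegative. Now apply Lemma 2.8 with $Y=Y_1$, $Q'=Y_2$ and $Q=\mathbb 1$. ∎

**Lemma 2.11.** *Let $Y$ have rank $r$. An element of $\mathbb Z_p[\Sigma_N]$ which is zero on $[r]^{\otimes N}$ acts on $Y^{\otimes N}$ by a $p$-power torsion endomorphism.*

*Proof.* Let $\mathcal H$ be the idempotent completion of $h\mathcal C^{\mathrm{dbl}}[1/p]$. The annihilator of $[r]^{\otimes N}$ in $\mathbb Q_p[\Sigma_N]$ is generated by a central idempotent $\epsilon$. In $\mathcal H$, the complement of $\epsilon Y^{\otimes N}$ has dimension $r^N$, and $Y^{\otimes N}\le[r^N]$. By Lemmas 2.6(4) and 2.7, $\epsilon Y^{\otimes N}=0$. ∎

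## 3 Extended powers

Throughout this section $\mathcal C$ is normalized. We compute the dimension of $Y^{\otimes p}_{hC_p}$ in Section 3.1. In Section 3.2 we separate the free part of $Y^{\otimes p}$ from the rest, and in Section 3.3 we bound the rest by a cell count.

### 3.1 The $\mathbb T$-action on the dimension

We use the following result of [KR25, Theorem B and §3.3]. The character of the $\Sigma_m$-object $Y^{\otimes m}$ is determined by the equivariant dimension $\dim Y\in E^0(B\mathbb T)$. On the component of an $m$-cycle $\tau$, it is the restriction of $\dim Y$ along the map $\langle\tau\rangle\to\mathbb T$ sending $\tau$ to $e^{2\pi i/m}$.

**Theorem 3.1.** *Let $Y$ be dualizable with $Y\le U$ for some $U$. Then $d(x)=\dim Y\in E^0(B\mathbb T)=E_0[[x]]$ is a constant integer.*

*Proof.* Let $m=p^k$, let $\sigma$ generate $C_m$, and consider $M=Y^{\otimes m}\in\mathcal C^{BC_m}$. As $C_m$ is abelian, $\sigma$ is an automorphism of $M$ in this category. Let $x$ be the Euler class of the character $\sigma\mapsto e^{2\pi i/m}$. For $a$ prime to $p$, the result just recalled, applied to the cycle $\sigma^a$, gives
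$$\mathrm{tr}(\sigma^a)=d([a^{-1}](x))\quad\text{in } E^0(BC_m)=E_0[[x]]/[m](x).\tag{1}$$

We evaluate this at a point of height one. Let $k'$ be an algebraic closure of the fraction field of $E_0/p$. The completion of $E_0$ at the prime $(p)$ is a Cohen ring, so there is an injective ring map $E_0\to W(k')$. Over $W(k')$ the formal group law has height one, so it is isomorphic to the multiplicative one. In this way $d$ becomes a power series $\tilde d(q)\in W(k')[[q-1]]$.

A primitive $m$-th root of unity $\zeta$ now defines a ring map from $E^0(BC_m)$ to the field $\Omega=W(k')[1/p](\zeta)$. It sends the right side of (1) to $\tilde d(\zeta^{1/a})$.

Extend the scalars of $h(\mathcal C^{BC_m})^{\mathrm{dbl}}$ along this map, and split idempotents. There $M$ is the sum of the eigenspaces $M_\xi$ of $\sigma$. We have $M\le U^{\otimes m}$, since this can be checked on underlying objects. So each $\dim M_\xi$ is an integer, by Lemma 2.6(5). Therefore
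$$\mathrm{tr}(\sigma^a)=\sum_\xi\xi^a\dim M_\xi$$
is the image of $\mathrm{tr}(\sigma)=\tilde d(\zeta)$ under the Galois automorphism $\zeta\mapsto\zeta^a$ of $\Omega$. Comparing with (1), we get $\tilde d(\zeta^{1/a})=\tilde d(\zeta^a)$.

Take $a=1+p$. The power series $\tilde d(q^{a^2})-\tilde d(q)$ vanishes at all $p$-power roots of unity, so it is zero. If $c(q-1)^j$ were the lowest nonconstant term of $\tilde d$, we would have $ca^{2j}=c$, which is impossible. Hence $d$ is constant, and it is an integer by Lemma 2.6(5). ∎

**Corollary 3.2.** *If $Y$ has rank $r$, then $\dim Y^{\otimes p}_{hC_p}=\frac{r^p-r}{p}+p^nr$.*

*Proof.* By the induced character formula [CCRY22, Theorem 5.20], this dimension is the integral of the character of $Y^{\otimes p}$ over the free loop space of $BC_p$. By Theorem 3.1 the character is the same as for $\mathbb 1^{\oplus r}$. For that object the formula is clear, since $E[BC_p]$ is free of rank $p^n$. ∎

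### 3.2 Steinberg objects

Let $r\ge1$, let $G=GL_r$ over $\mathbb Z_p$, and let $V=[r]$ be its standard representation. The map $\mathbb Z_p[\Sigma_N]\to\mathrm{End}_G(V^{\otimes N})$ is surjective, and the same holds modulo $p$ [dCP76, §4]. The following is a form of Haboush's argument.

**Lemma 3.3.** *Let $Q\to\mathbb Z_p$ be a surjection of $G$-lattices onto the trivial one. There is an idempotent $e\in\mathbb Z_p[\Sigma_N]$ such that $S=e(V)$ is nonzero and $\mathrm{id}_S$ lifts to a $G$-invariant element of $\mathrm{End}(S)\otimes Q$.*

*Proof.* Let $\lambda=(p^j-1)\cdot(r-1,\dots,1,0)$, and let $S=\nabla(\lambda)$ be the induced module. It is a Steinberg module, so it is also the Weyl module of weight $\lambda$ [Jan03, II.3.18]. The partition $\lambda$ is $p$-regular. Hence the tilting module $S/p$ is a summand of $V^{\otimes|\lambda|}/p$ [Erd94, §4]. Lifting an idempotent, we get $S=e(V)$.

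Let $Q'$ be the kernel of the surjection. For large $j$, the weight $\lambda+\mu$ is dominant for all weights $\mu$ of $Q'$. By the tensor identity and Kempf vanishing, $S\otimes Q'$ is then filtered by the modules $\nabla(\lambda+\mu)$. Therefore $\mathrm{Ext}^1_G(S,S\otimes Q')=0$ [Jan03, II.4.13 and II.B.4], and $S\otimes Q\to S$ splits. ∎

Let $\sigma$ generate $C_p$, and write $\mathrm{Tr}(u)=\sum_i\sigma^iu\sigma^{-i}$.

**Corollary 3.4.** *In each of the following cases there are an idempotent $e\in\mathbb Z_p[\Sigma_N]$ with $S=e(V)\ne0$ and an element $u\in e\mathbb Z_p[\Sigma_{N+m}]e$ which acts on $S\otimes V^{\otimes m}$ as stated.*

1. *For $m=p$: we have $(\sigma-1)(1-\mathrm{Tr}\,u)=0$.*
2. *For any $m$: we have $gu=u=ug$ for all $g\in\Sigma_m$, and the partial trace of $u$ over $V^{\otimes m}$ is $\mathrm{id}_S$.*

*Proof.* For (1), apply Lemma 3.3 to
$$Q=\{(c,u)\in\mathbb Z_p\oplus\mathrm{End}(V^{\otimes p})\mid(\sigma-1)(c-\mathrm{Tr}\,u)=0\}$$
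and the map $(c,u)\mapsto c$. This map is onto: take for $u$ the projection to a set of representatives of the free orbits in the standard basis.

For (2), let $Q\subseteq\mathrm{End}(V^{\otimes m})$ be defined by the equations $gu=u=ug$, and map it to $\mathbb Z_p$ by the trace. This map is onto: take the projection to the basis vector $v_1^{\otimes m}$.

In both cases the resulting $G$-endomorphism of $S\otimes V^{\otimes m}$ comes from the group ring. ∎

**Proposition 3.5.** *Let $Y$ have rank $r\ge1$. There are an object $S$ of some rank $s\geq1$, with trivial action, and a decomposition*
$$S\otimes Y^{\otimes p}\simeq M\oplus Z\quad\text{in }\mathcal C^{BC_p}$$
*with the following properties.*

1. *$M$ is a retract of $\mathrm{Ind}_1^{C_p}M$, and both $M$ and $M^{hC_p}$ have finite rank.*
2. *The underlying object of $Z$ has rank $rs$, and $\dim Z^{hC_p}=p^nrs$.*

*Proof.* Take $e$ and $u$ from Corollary 3.4(1), and put $S=e(Y)$ and $t=\mathrm{Tr}\,u$. The ring $\mathbb Z_p[t]$ is a finite product of local rings. Let $f$ be its idempotent such that $t$ is invertible on $f$ and topologically nilpotent on $1-f$. Write $f=tt'$ with $t'\in f\mathbb Z_p[t]$, and put $v=fut'$. Then $v=fvf$ and $\mathrm{Tr}\,v=f$.

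We first compute on $e(V)\otimes V^{\otimes p}$, where $\sigma$ has trace $rs$. The element $1-t$ is invertible on the image of $1-f$, so $\sigma$ is the identity there. The image of $f$ is a projective $\mathbb Z_p[C_p]$-module, so $\sigma$ has trace zero on it. Hence $1-f$ has rank $rs$, and the invariants in the image of $f$ have rank $s(r^p-r)/p$.

The transfer of $v$ is an endomorphism of $S\otimes Y^{\otimes p}$ in $\mathcal C^{BC_p}$ which lifts $f$. Let $M$ be its mapping telescope, and let $Z$ be the fiber of $S\otimes Y^{\otimes p}\to M$. On underlying objects this is the splitting defined by $f$. So $M$ and $Z$ have finite rank by Lemma 2.10, and $Z$ has rank $rs$.

We have $\mathrm{id}_M=\mathrm{Tr}\,v$ in $h\mathcal C$. Thus for every $M'\in\mathcal C^{BC_p}$, the $C_p$-module $\pi_*\hom_{\mathcal C}(M,M')$ is cohomologically trivial. By the homotopy fixed point spectral sequence, equivariant maps out of $M$ are determined by their underlying maps. In particular the boundary map $M\to\Sigma Z$ is null, and $\mathrm{id}_M$ is the transfer of $v$. This gives the decomposition, and it exhibits $M$ as a retract of $\mathrm{Ind}_1^{C_p}M$.

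On fixed points, the identity factors as
$$M^{hC_p}\xrightarrow{\ \text{restriction}\ }M\xrightarrow{\ v\ }M\xrightarrow{\ \text{transfer}\ }M^{hC_p}.$$
So $M^{hC_p}$ has finite rank, and its dimension is the trace of $v\sum_i\sigma^i$. The trace of an element of the group ring depends only on $r$, so it equals $s(r^p-r)/p$. Subtracting this from $s\cdot\dim Y^{\otimes p}_{hC_p}$ and using Corollary 3.2, we get $\dim Z^{hC_p}=p^nrs$. ∎

### 3.3 The rank of an extended power

Let $Z\in\mathcal C^{BC_p}$ have underlying object of rank $z$, and put $Z'=Z^{hC_p}$. The ring $E^0(BC_p)=E_0[x]/g(x)$ acts on $Z'$. Here $g(x)=xh(x)$ is the Weierstrass polynomial of $[p](x)$, so that $g\equiv x^{p^n}$ and $h\equiv x^{p^n-1}$ modulo $\mathfrak m$.

The element $x$ is the Euler class of a faithful complex character. The unit circle of this character has two free cells. This gives a cofiber sequence
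$$\Sigma^{-1}Z\to Z'/x\to Z,\tag{2}$$
in which the composite $Z'\to Z'/x\to Z$ is the restriction map.

**Lemma 3.6.** *If $\varphi\in E_0[x]$ and $\varphi\equiv x^j$ modulo $\mathfrak m$, then $K\otimes Z'/\varphi\le\kappa\otimes[jz|jz]$.*

*Proof.* As $\mathfrak m$ acts by zero on $K$, we have $K\otimes Z'/\varphi\simeq K\otimes Z'/x^j$. The object $Z'/x^j$ is an iterated extension of $j$ copies of $Z'/x$. Now apply (2) and Lemmas 2.6 and 2.9. ∎

**Proposition 3.7.** *If $\dim Z'=p^nz$, then $Z'$ has rank $p^nz$.*

*Proof.* Since $g$ is null on $Z'$, we have $Z'/g\simeq Z'\oplus\Sigma Z'$. By Lemma 3.6,
$$Z'\otimes(\mathbb 1\oplus\Sigma\mathbb 1)\otimes K\le[p^nz]\otimes[1|1]\otimes\kappa.$$
Apply Lemma 2.8 with $Q=(\mathbb 1\oplus\Sigma\mathbb 1)\otimes K$ and $Q'=0$. ∎

**Theorem 3.8.** *If $Y$ has finite rank, then so does $\mathrm{Sym}^mY$ for every $m$.*

*Proof.* An object of rank $0$ is zero, so assume that the rank is positive. By Propositions 3.5 and 3.7, the object $S\otimes Y^{\otimes p}_{hC_p}\simeq M^{hC_p}\oplus Z^{hC_p}$ has finite rank. By Corollary 3.2 and Lemma 2.8 with $Q=S$, so does $Y^{\otimes p}_{hC_p}$.

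A Sylow $p$-subgroup $\Pi\subseteq\Sigma_m$ is a product of iterated wreath powers of $C_p$. Hence $Y^{\otimes m}_{h\Pi}$ is a tensor product of iterated cyclic extended powers of $Y$, and has finite rank. The object $\mathrm{Sym}^mY$ is a retract of it. ∎

## 4 Local freeness

In Section 4.1 we use Theorem 3.8 to split extensions. In Section 4.2 we deduce that the braiding of an object of finite rank is locally a permutation action, and that Deligne's element is not nilpotent. The main theorems follow in Section 4.3. Until then, $\mathcal C$ is normalized.

### 4.1 Splitting extensions

**Proposition 4.1.** *Let $f\colon Y\to\Sigma Y'$ be a map, where $Y$ and $Y'$ have finite rank. Then $f$ becomes null over some cover.*

*Proof.* By duality we may assume $Y'=\mathbb 1$. Let $\mathbb 1\to\widetilde Y\to Y$ be the extension classified by $f$, and let $R$ be the free commutative algebra on the pointed object $\widetilde Y$. The extension splits over $R$. It remains to show that $R$ is a cover.

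Filter $\widetilde Y$ with $\mathbb 1$ in degree $0$ and $Y$ in degree $1$. Passing to the associated graded commutes with forming free algebras. So $R=\mathrm{colim}\,R_m$, with $R_0=\mathbb 1$ and $R_m/R_{m-1}\simeq\mathrm{Sym}^mY$. Let $q\colon R_m\to C$ be the cofiber of $\mathbb 1\to R_m$. By Theorem 3.8 and Lemma 2.10, $C$ has some finite rank $c$, and $R_m$ has rank $c+1$.

Suppose that $R$ is not a cover. By Lemma 2.2 there are $m$ and a nonzero algebra $B'$ such that $B'\otimes q$ is a split monomorphism. Then so is $B'\otimes q^{\otimes N}$, since $q^{\otimes N}$ is a composite of maps of the form $\mathrm{id}\otimes q\otimes\mathrm{id}$. The same then holds for its retract
$$B'\otimes e_{c+1}(R_m)\to B'\otimes e_{c+1}(C).$$
The target is zero, while $e_{c+1}(R_m)$ is faithful. This contradicts $B'\ne0$. ∎

**Definition 4.2.** A statement holds *locally* if for every nonzero algebra $B$ there is a commutative algebra $R$ such that $R\otimes B\ne0$, the category $\mathrm{Mod}_R(\mathcal C)$ is normalized, and the statement holds in it.

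By Lemma 2.3, the map $f$ in Proposition 4.1 is locally null. Finitely many local statements can be arranged one after another.

**Corollary 4.3.** *If $S$ has rank $s\geq1$, then the coevaluation $\mathbb 1\to S\otimes S^\vee$ locally has a retraction.*

*Proof.* Let $C$ be its cofiber, so that $\dim C=s^2-1$. The coevaluation splits after tensoring with $S$. Hence
$$(C\oplus\mathbb 1)\otimes S\simeq S\otimes S^\vee\otimes S\le[s^3].$$
By Lemma 2.8, $C$ has finite rank. Apply Proposition 4.1 to the boundary map $C\to\Sigma\mathbb 1$. ∎

**Proposition 4.4.** *Let $Z\in\mathcal C^{BC_p}$ have underlying rank $z$, and assume that $\dim Z^{hC_p}=p^nz$. Then the action on $Z$ is locally trivial.*

*Proof.* We keep the notation of Section 3.3. The object $Z'$ has rank $p^nz$ by Proposition 3.7. Let $Z''$ be the fiber of the restriction map $Z'\to Z$, so that $\dim Z''=(p^n-1)z$. We first show that $Z''$ locally has finite rank.

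The factorization $g=xh$ gives a cofiber sequence $Z'/h\to Z'/g\to Z'/x$. Let $\phi$ be the composite $Z'/g\to Z'/x\to Z$. By (2), its fiber is an extension of $\Sigma^{-1}Z$ by $Z'/h$. So Lemma 3.6 gives
$$K\otimes\mathrm{fib}(\phi)\le\kappa\otimes[(p^n-1)z\,|\,p^nz].$$

Under the splitting $Z'/g\simeq Z'\oplus\Sigma Z'$, the first component of $\phi$ is the restriction map. The second component is a map $\Sigma Z'\to Z$. By Proposition 4.1 and $2$-periodicity, we may assume that it is null. Then $\mathrm{fib}(\phi)\simeq Z''\oplus\Sigma Z'$, and $\Sigma Z'\ge[0|p^nz]$. Lemma 2.8, with $Q=K$ and $Q'=\Sigma Z'$, shows that $Z''$ has finite rank.

By Proposition 4.1 again, we may assume that the boundary map $Z\to\Sigma Z''$ is null. Then the restriction map $Z^{hC_p}\to Z$ has a section. Its mate is an equivariant map from $Z$ with the trivial action to $Z$ with the given action. The underlying map is the identity, so the mate is an isomorphism. ∎

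### 4.2 The braiding

**Definition 4.5.** Let $\Pi$ be a finite group. An object of $\mathcal C^{B\Pi}$ is a *permutation object* if it is a retract of a finite sum of objects $\mathrm{Ind}_H^\Pi T$, where $T$ has finite rank and trivial $H$-action.

Permutation objects are closed under external products and induction. By the double coset formula, they are also closed under restriction along any homomorphism.

**Proposition 4.6.** *Let $Y$ have finite rank, let $m=p^j$, and let $\Pi_j\subseteq\Sigma_m$ be a Sylow $p$-subgroup. Then $Y^{\otimes m}$ is locally a permutation object for $\Pi_j$.*

*Proof.* Let $j=1$ and $Y\neq 0$, and take $S$, $M$ and $Z$ from Proposition 3.5. By Corollary 4.3, $Y^{\otimes p}$ is locally an equivariant retract of $S^\vee\otimes(M\oplus Z)$. The object $M$ is a permutation object. So is $Z$ locally, by Proposition 4.4.

For the inductive step, suppose that $Y^{\otimes m}$ is a retract of $\bigoplus_i\mathrm{Ind}_{H_i}^{\Pi_j}T_i$. Then $Y^{\otimes pm}$ is a retract of the $p$-th tensor power of this sum, as an object with an action of $\Pi_{j+1}=\Pi_j\wr C_p$.

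The mixed terms of the tensor power are induced from external products over $\Pi_j^{\,p}$. The diagonal terms are $\mathrm{Ind}_{H_i\wr C_p}^{\Pi_{j+1}}(T_i^{\otimes p})$, where $H_i\wr C_p$ acts through $C_p$. Apply the case $j=1$ to each $T_i$. ∎

**Lemma 4.7.** *Let $W$ be a permutation object for $\Pi$, and let $\lambda\in[W,\mathbb 1]$ be $\Pi$-invariant modulo torsion. Then $\lambda$ agrees modulo torsion with a map which factors through $W\to W_{h\Pi}$.*

*Proof.* The assertion passes to sums and retracts, so let $W=\mathrm{Ind}_H^\Pi T$. The components of $\lambda$ all agree, modulo torsion, with one map $\lambda_1\colon T\to\mathbb 1$. Use the composite $W_{h\Pi}\simeq T[BH]\to T\xrightarrow{\lambda_1}\mathbb 1$. ∎

For a dualizable object $Y$, let $\delta$ be the coevaluation, regarded as an element of the free commutative algebra $\mathrm{Sym}(Y\oplus Y^\vee)$. Its $m$-th power is the composite
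$$\delta^m\colon\mathbb 1\xrightarrow{\ \mathrm{coev}\ }Y^{\otimes m}\otimes(Y^\vee)^{\otimes m}\to\mathrm{Sym}^mY\otimes\mathrm{Sym}^mY^\vee.$$

**Proposition 4.8.** *If $Y$ has rank $r\ge1$ and $m=p^j$, then $\delta^m$ locally has a retraction.*

*Proof.* Take $e$ and $u$ from Corollary 3.4(2). Put $S=e(Y)$ and $W=Y^{\otimes m}\otimes(Y^\vee)^{\otimes m}$. By Corollary 4.3 and Proposition 4.6, we may assume that the coevaluation of $S$ has a retraction $\rho$, and that $W$ is a permutation object for $\Pi_j\times\Pi_j$.

The action of $u$ on $S\otimes Y^{\otimes m}$ has a mate $u'\colon W\to S\otimes S^\vee$. By Lemma 2.11, $u'$ is invariant under $\Sigma_m\times\Sigma_m$ modulo torsion.

The composite $u'\circ\mathrm{coev}$ is the partial trace of $u$. It is given by an element of $\mathbb Z_p[\Sigma_N]$ which depends only on $u$ and $r$. By Lemma 2.11 again, it agrees with the coevaluation of $S$ modulo torsion. As $E_0$ is torsion-free, the map $\lambda=\rho u'$ satisfies $\lambda\circ\mathrm{coev}=1$.

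By Lemma 4.7, $\lambda$ extends over $W_{h(\Pi_j\times\Pi_j)}$ modulo torsion. Precompose this extension with the transfer from $W_{h(\Sigma_m\times\Sigma_m)}$. We get a map
$$\mathrm{Sym}^mY\otimes\mathrm{Sym}^mY^\vee\to\mathbb 1$$
whose restriction to $W$ is $[\Sigma_m:\Pi_j]^2\lambda$ modulo torsion. It sends $\delta^m$ to the unit $[\Sigma_m:\Pi_j]^2$. ∎

### 4.3 Fiber functors

We return to an arbitrary tensor category $\mathcal C$.

**Theorem 4.9.** *A dualizable object $X$ has rank $r$ if and only if $R\otimes X\simeq R^{\oplus r}$ as $R$-modules for some cover $R$.*

*Proof.* Suppose that such an $R$ exists. If $e$ kills $[r]$, then $R\otimes\mathrm{End}(e(X))=0$, so $e(X)=0$. The algebra $R$ stays nonzero at every geometric point $E(L)$. By Lemma 2.3 there is a map $E(L)\to E(L')$ after which $\dim X=r$. This map is injective on $\pi_0$, so $X$ has rank $r$.

We prove the converse by induction on $r$. If $r=0$, then $X=0$. Otherwise let
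$$R_1=\mathrm{Sym}(X\oplus X^\vee)[\delta^{-1}].$$
Suppose that $R_1$ is not a cover. By Lemma 2.2, $B'\otimes\delta^m$ is null for some nonzero algebra $B'$ and some $m=p^j$. By Lemma 2.3 and Proposition 4.8, there is a base change which keeps $B'$ nonzero and after which $\delta^m$ has a retraction. This is a contradiction, so $R_1$ is a cover.

Over $R_1$ we have tautological maps $R_1\to R_1\otimes X\to R_1$, and their composite is the unit $\delta$. Hence $R_1\otimes X\simeq R_1\oplus X'$. By Lemma 2.10, $X'$ has rank $r-1$ after base change to any geometric point of $\mathrm{Mod}_{R_1}(\mathcal C)$. If $e$ kills $[r-1]$, then $\mathrm{End}(e(X'))$ vanishes at all these points, so $e(X')=0$ by Lemma 2.3. Thus $X'$ has rank $r-1$.

By induction, $X'$ becomes free over a cover in $\mathrm{Mod}_{R_1}(\mathcal C)$. This algebra is also a cover in $\mathcal C$. ∎

**Theorem 4.10.** *Assume that $\mathcal C$ is generated under colimits and desuspensions by objects $X_i$ of finite ranks $r_i$. For every nonzero algebra $B$ there is a fiber functor $\omega\colon\mathcal C\to\mathrm{Mod}^\wedge_{E(L)}$ with $\omega(B)\ne0$ and $\omega(X_i)\simeq E(L)^{\oplus r_i}$.*

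*Proof.* For each $i$ choose a cover over which $X_i$ is free, and let $R$ be their tensor product. It is a cover by Lemma 2.2. By Lemma 2.3 there is a commutative $R$-algebra $R'$ such that $R'\otimes B\ne0$ and $\Gamma R'\simeq E(L)$.

The category $\mathrm{Mod}_{R'}(\mathcal C)$ is generated by its unit, and $\Gamma$ preserves colimits. Hence $\Gamma$ is a symmetric monoidal isomorphism $\mathrm{Mod}_{R'}(\mathcal C)\simeq\mathrm{Mod}^\wedge_{E(L)}$. Take $\omega=\Gamma(R'\otimes-)$. ∎

The remaining assertions of Theorem B follow by taking $B=\mathbb 1$, and $B=\mathrm{End}(W)$ for a nonzero dualizable object $W$.

## 5 Symmetric fusion categories

For fusion categories, the hypothesis of Theorem 4.10 follows from Deligne's theorem in characteristic $0$. We check this first, and then identify the Tannakian group.

**Definition 5.1.** A *symmetric fusion category over $E$* is a tensor category with $\Gamma(\mathbb 1)=E$ which is generated by finitely many dualizable objects $X_0=\mathbb 1,X_1,\dots,X_k$ such that:

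1. $\hom(X_i,X_j)=0$ for $i\ne j$, and $E\to\hom(X_i,X_i)$ is an isomorphism;
2. tensor products and duals of the $X_i$ are finite sums of shifts of the $X_j$.

**Lemma 5.2.** *For each $i$, either $X_i$ or $\Sigma X_i$ has finite rank.*

*Proof.* Let $\mathcal S\subseteq h\mathcal C$ consist of the finite sums of shifts of the $X_j$. It is closed under retracts, and its morphism groups are finite free $E_0$-modules.

Extending scalars to an algebraic closure of $\mathrm{Frac}(E_0)$, we get an ordinary symmetric fusion category in characteristic $0$. By [Del02], it has a fiber functor to super vector spaces which sends each simple object to a purely even or a purely odd space. The object $\Sigma\mathbb 1$ is odd. So after a shift, $X_i$ is even, of some dimension $r$. If $e$ kills $[r]$, then $e(X_i)\in\mathcal S$ vanishes after extension of scalars, and is therefore zero. ∎

We use three facts from [HL13, §5]. For a finite abelian $p$-group $D$ with dual $\widehat D$, there is an isomorphism $E[D]\simeq E^{B^n\widehat D}$ of commutative $E$-algebras. For an $n$-truncated $p$-finite space $A$, we have $\mathrm{Mod}^\wedge_{E^A}\simeq\mathrm{Fun}(A,\mathrm{Mod}^\wedge_E)$. Finally, $A\mapsto E^A$ is fully faithful on such spaces, by [HL13, Corollary 5.4.10] together with [BSY22].

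**Theorem 5.3.** *Let $\mathcal C$ be a symmetric fusion category over $E(L)$. After enlarging $L$, there is a symmetric monoidal isomorphism $\mathcal C\simeq\mathrm{Fun}(\mathcal X,\mathrm{Mod}^\wedge_E)$, with $\mathcal X$ as in Theorem C.*

*Proof.* By Lemma 5.2 and Theorem 4.10, after shifting the $X_i$ and enlarging $L$, there is an $E$-linear fiber functor $\omega$ for which all $\omega(X_i)$ are even and free.

*Descent.* The right adjoint of $\omega$ sends $E$ to the commutative algebra
$$A\simeq\bigoplus_iX_i\otimes\omega(X_i)^\vee,$$
and identifies $\mathrm{Mod}^\wedge_E$ with $\mathrm{Mod}_A(\mathcal C)$. The unit is a retract of $A$, so descent holds [Mat16, Proposition 3.22]:
$$\mathcal C\simeq\mathrm{Tot}\,\mathrm{Mod}^\wedge_{H^{\otimes\bullet}}.\tag{3}$$
Here $H=\omega(A)$ is a cogroup in commutative $E$-algebras.

As a coalgebra, $\pi_0H$ is a sum of matrix coalgebras, one for each $X_i$. Thus $\mathcal G=\mathrm{Spec}\,\pi_0H$ is a finite flat linearly reductive group scheme over $E_0$. Its representations on finite free modules form the homotopy category of finite sums of the $X_i$.

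The ring $E_0$ is strictly henselian. By [AOV08, §2], the identity component $\mathcal G^0$ is diagonalizable, with character group a finite $p$-group $D$, and $\Delta=\mathcal G/\mathcal G^0$ is constant of order prime to $p$. Accordingly $H\simeq\prod_{\gamma\in\Delta}H_\gamma$.

*The identity component.* The $X_i$ on which $\mathcal G^0$ acts trivially generate a tensor subcategory. Applying the construction of $A$ to it, we get a commutative algebra $O$ with a map $O\to A$ and with $\omega(O)\simeq E^\Delta$. The functor $\omega$ factors through a fiber functor $\omega^0$ on $\mathcal C^0=\mathrm{Mod}_O(\mathcal C)$. The cogroup attached to $\omega^0$ is $H\otimes_{E^\Delta}E=H_1$.

The spectrum of $O$-linear maps $O\otimes X_i\to O\otimes X_j$ is even. Its $\pi_0$ is the module of $\mathcal G^0$-linear maps between the corresponding representations. Hence $\mathcal C^0$ is generated by mutually orthogonal invertible objects $I_d$, indexed by $d\in D$.

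Consider the subspectrum of the Picard spectrum of $\mathcal C^0$ spanned by the $I_d$. The functor $\omega^0$ maps it to $\Sigma E^\times$ by an isomorphism on connected covers. The fiber of this map is therefore the discrete group $D$. We obtain a symmetric monoidal isomorphism from $D$-graded $E$-modules, with the Day convolution, to $\mathcal C^0$. Under it, $\omega^0$ is the direct sum functor. It follows that $H_1\simeq E[D]\simeq E^{B^n\widehat D}$.

*Conclusion.* Enlarge $L$ so that every $H_\gamma$ has a map of $E$-algebras to $E$, using Lemma 2.3. Translation by this point identifies $H_\gamma$ with $H_1$. So $H\simeq E^G$ for the space $G=\Delta\times B^n\widehat D$. By full faithfulness, the cogroup structure on $H$ comes from a group structure on $G$. Then (3) becomes
$$\mathcal C\simeq\mathrm{Tot}\,\mathrm{Fun}(G^{\times\bullet},\mathrm{Mod}^\wedge_E)\simeq\mathrm{Fun}(BG,\mathrm{Mod}^\wedge_E).$$
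The space $\mathcal X=BG$ has $\pi_1=\Delta$ and $\pi_{n+1}=\widehat D$, and no other nonzero homotopy groups. ∎
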